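# Local uniformization of quasi-excellent domains by extracting $p$-th roots

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every valuation of residue characteristic $p>0$ on a quasi-excellent domain can be uniformized, and any finite set of elements monomialized, after a finite tower of degree $p$ extensions, each obtained by extracting a $p$-th root. In characteristic $p$ this extends Temkin's inseparable local uniformization from varieties to all quasi-excellent schemes. In characteristic $p$ one may also use Artin–Schreier extensions instead. In mixed characteristic the result is new already for schemes of finite type over $\mathbb Z$.

## 1. Introduction

### Known results

Local uniformization of quasi-excellent schemes is known in residue characteristic zero [Hi, T1, T5] and in dimension at most three [CP]. In general one has had to extend the function field, and the problem is to control the extension.

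* Knaf and Kuhlmann [KK] treat function fields over a field and, under further hypotheses, over a regular local ring of dimension at most two. Up to an inseparable extension of constants, their extension is Galois or lies in a separably tame hull. The primes dividing its degree are not controlled.
* Temkin [T3] shows that a purely inseparable extension suffices for varieties over a field. In [T3, §1.2] he proposes extending this to quasi-excellent schemes of characteristic $p$, and to mixed characteristic with extensions of $p$-power degree.
* Temkin [T4], improving on de Jong [dJ] and Gabber, constructs regular alterations whose degree is divisible only by residue characteristics. The scheme must be of finite type over a quasi-excellent scheme of dimension at most three. Only the degree is controlled, together with separability over a perfect field.
* For arbitrary quasi-excellent schemes, Gabber's weak local uniformization [ILO, Exp. VII, IX] avoids one given invertible prime $\ell$ at a time.

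### New results

Fix a prime $p$. We treat two cases in parallel, each with its own *step polynomials*:

* **(R)** the polynomials $X^p-a$, in characteristic $0$ or $p$;
* **(AS)** the polynomials $X^p-c^{p-1}X-a$ with $c\ne0$, in characteristic $p$.

A step polynomial over a field is either irreducible or has a root there. A *tower* is a finite succession of field extensions, each generated by a root of an irreducible step polynomial. In characteristic $p$, the towers of type (R) are exactly the finite purely inseparable extensions.

If a ring $B$ maps to a valuation ring $V$, its *center* is the preimage of the maximal ideal of $V$, and $B_V$ denotes the localization at the center. We call $z$ a *monomial* in a local ring $R$ if **$R$ is regular** and $z$ is a unit times a product of powers of members of a regular system of parameters. Every divisor of a monomial is a monomial in the same parameters.

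**Theorem 1.** *Let $A$ be a quasi-excellent domain with fraction field $F$. Let $V\supseteq A$ be a valuation ring of $F$ of residue characteristic $p$, and let $Z\subset V\setminus\{0\}$ be finite. There exist a tower $F'/F$ of type (R), a valuation ring $V'$ of $F'$ over $V$, and a finitely generated $A$-subalgebra $B\subseteq V'$ with fraction field $F'$ such that:*

1. *$B_{V'}$ is regular;*
2. *the elements of $Z$ are monomials in one regular system of parameters of $B_{V'}$;*
3. *the degree $[F'^h:F^h]$ of the henselizations is a power of $p$.*

*If $\operatorname{char}F=p$, the same holds with a tower of type (AS).*

We prove a more precise statement.

**Theorem 2.** *In either case (R) or (AS), let $M$ be a henselian valued field in which every step polynomial has a root. Suppose that its valuation ring $V$ has residue characteristic $p$. Let $A\subseteq V$ be a quasi-excellent subring and $0\neq z\in A$. Then there is a finitely generated $A$-subalgebra $B\subseteq V$ such that $\operatorname{Frac}B$ is a tower over $\operatorname{Frac}A$ and $z$ is a monomial in $B_V$.*

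**Corollary 3.** *Let $X$ be an integral noetherian quasi-excellent scheme and $Z\subsetneq X$ a closed subset. There are finitely many dominant morphisms of finite type $Y_i\to X$, with $Y_i$ regular and integral, such that:*

* *every valuation of $k(X)$ centered on $X$ extends to one centered on some $Y_i$;*
* *the preimage of $Z$ in $Y_i$ is the support of a strict normal crossings divisor, possibly empty;*
* *$k(Y_i)/k(X)$ is trivial or a tower of type (R) for a residue characteristic of $X$.*

**Corollary 4.** *Let $V$ be a perfect valuation ring of characteristic $p$, or a henselian valuation ring of residue characteristic $p$ in which every element is a $p$-th power. For every quasi-excellent subring $A$, the ring $V$ is a directed union of regular local rings essentially of finite type over $A$.*

To our knowledge, the following are new.

* In characteristic $p$, inseparable local uniformization holds for all quasi-excellent domains, including complete local domains with arbitrary residue field. It includes monomialization in every rank.
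* In mixed characteristic, extracting $p$-th roots suffices. This is new for finitely generated $\mathbb Z$-algebras. For general quasi-excellent domains, even the $p$-power degree is new.
* In characteristic $p$, a separable extension whose Galois closure has $p$-power degree suffices. This is new for varieties.

Corollary 4 was known for perfect valuation rings over $\mathbb F_p$ and for absolutely integrally closed valuation rings; see [AD, §4] and [Ly, §7].

We do not obtain a global alteration, or the simultaneous version for several extensions that Temkin also proposes. Our towers need not be Galois. In mixed characteristic the residue extension has $p$-power degree, but we do not claim that it is purely inseparable.

### Method

For a valuation of rank one, we pass from $A$ to a smooth affinoid space over a discretely valued field. We fiber it by curves, following the inductive pattern of [dJ, KK, T3]. Extracting roots of the coordinates of the base makes its completed residue field perfectoid. An averaging argument in the style of Tate then splits discs and annuli in the fiber. The use of such fields to split discs is due to Temkin [T2, T3].

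We keep the entire induction analytic, and we produce a *rational* domain with a regular model. Such a model descends to $A$ by approximation. The constant fields of the discs are then realized by analytic functions and never have to be adjoined to $F$. The reduction to rank one adapts [NS] and [T6].

## 2. Conventions and quoted results

Quasi-excellent rings are noetherian. "Affinoid" means strictly affinoid, and points are Berkovich points. "Smooth" and "étale" are meant in the rigid sense, so boundary is allowed. We write $\mathbb B^n$ for the closed unit polydisc, $\|\cdot\|$ for the supremum norm, and $K^\circ$ for the valuation ring of $K$.

We use standard affinoid theory [BGR]. In particular:

* a rational domain in a rational domain is rational;
* the supremum norm of a reduced affinoid algebra is complete;
* a power-bounded element of a quotient of $K\langle T_1,\dots,T_s\rangle$ is integral over $K^\circ\langle T_1,\dots,T_s\rangle$.

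We also use the following results.

**(F1)** Quasi-excellence passes to algebras essentially of finite type. The map from a quasi-excellent ring to any ideal-adic completion is regular [St, Tag 0AH2]. If a valuation ring of an algebraic extension of $\operatorname{Frac}A$ dominates the noetherian local domain $A$, then its rank and its residual transcendence degree over $A$ are finite [Ab].

**(F2)** In a complete noetherian local ring of residue characteristic $p$, any lift of a $p$-basis of the residue field lies in a Cohen subring. In equal characteristic this is a coefficient field [Bo, §2].

**(F3)** (Nagata's Jacobian criterion [Ma, Theorem 30.10].) Let $Q$ be a prime of $S=k[[T_0,\dots,T_s]]$. Let $f_1,\dots,f_r\in Q$ be part of a regular system of parameters of $S_Q$. Then the matrix $(\partial f_l)$, where $\partial$ runs over all derivations of $S$, has rank $r$ modulo $Q$.

**(F4)** If $A$ is a quasi-excellent domain containing $\mathbb Q$ and $0\ne z\in A$, there is a proper birational morphism to $\operatorname{Spec}A$ from a regular scheme on which $\{z=0\}$ has strict normal crossings support [Hi, T1, T5].

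**(F5)** On a smooth affinoid curve over a complete algebraically closed field, a point of type 1 or 4 has an open disc as a neighborhood. A point of type 3 lies on the skeleton of an open annulus which is a neighborhood of it [Be, §3.6].

**(F6)** Completed residue fields of perfectoid affinoids are perfectoid [Sch, Corollary 6.7]. If $L$ is a finite extension of a perfectoid field $K$, then $L^\circ$ is almost finite étale over $K^\circ$ [GR, §6.6], [Sch, Proposition 5.23]. In particular, the diagonal idempotent of $L\otimes_KL$, multiplied by any $\varepsilon\in K$ with $|\varepsilon|<1$, comes from $L^\circ\otimes_{K^\circ}L^\circ$.

## 3. Curves over a perfectoid field

Let $K$ be a perfectoid field. It is perfect and its value group is dense. Let $\mathbb C$ be its completed algebraic closure.

**Lemma 3.1.** *Let $L/K$ be finite Galois and $H\subseteq\operatorname{Gal}(L/K)$ a subgroup. Let $a_\sigma\in L$ for $\sigma\in H$, with $a_1=1$, and let $\gamma<1$. There is $\omega\in L^\circ$ with $\left|\sum_{\sigma\in H}\sigma(\omega)a_\sigma\right|>\gamma$.*

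*Proof.* Choose $\varepsilon\in K$ with $\gamma<|\varepsilon|<1$. By (F6) there are finitely many $\eta_i,\omega_i\in L^\circ$ such that $\sum_i\eta_i\sigma(\omega_i)$ equals $\varepsilon$ for $\sigma=1$ and $0$ otherwise. Then
$$\sum_i\eta_i\sum_{\sigma\in H}\sigma(\omega_i)a_\sigma=\varepsilon,$$
so one of the $\omega_i$ works. ∎

Call a $K$-affinoid *standard* if its algebra is $m\langle T\rangle$ or $m\langle T,c/T\rangle$, where $m/K$ is finite and $c\in m$ satisfies $0<|c|<1$.

**Proposition 3.2.** *Let $t:C\to\mathbb B^1_K$ be an étale morphism of affinoids, and let $x\in C$ be a point not of type 2. Then $x$ lies in a standard rational domain of $C$.*

*Proof.* Choose $\bar x\in C_{\mathbb C}$ over $x$.

**Types 1 and 4.** By (F5), $\bar x$ lies in an open disc with a coordinate $S$. The function $t$ is nonconstant on this disc, so it takes a value algebraic over $K$. Let $P$ be the minimal polynomial of that value and put $h=P(t)\in\mathcal O(C)$.

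Choose a radius $r\in|\mathbb C^\times|$, smaller than that of the disc, such that $\{|S|<r\}$ contains $\bar x$ and a zero of $h$, and $h$ has no zero on $|S|=r$. Then $|h|=|a||S|^d$ with $d\ge1$ on some annulus $r\le|S|<r'$. Hence $\{|S|\le r\}$ is a connected component of $\{|h|\le|a|r^d\}\subseteq C_{\mathbb C}$.

Let $D_1$ be the connected component containing $x$ of $\{|h|\le|a|r^d\}\subseteq C$. It is a rational domain. Choose a finite Galois extension $L/K$, with group $G$, over which its geometric components are defined. The group $G$ permutes them transitively. Rescale and approximate $S$, enlarging $L$ if necessary. The component $\Delta$ of $(D_1)_L$ below $\bar x$ then has algebra $L\langle S\rangle$, and $|S(\bar x)|<1$.

Let $U=\{|S|<1\}\subset\Delta$ and let $H\subseteq G$ be its stabilizer. Distinct translates of $U$ are disjoint, since they are residue classes of components. For $\sigma\in H$, the function $\sigma(S)$ is another coordinate on $\Delta$ whose reduction vanishes at the origin. So there are $0<\gamma<1$ and $a_\sigma\in L$ with
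$$|a_\sigma|=1,\qquad a_1=1,\qquad \|\sigma(S)-a_\sigma S\|\le\gamma,\qquad |S(\bar x)|\le\gamma .$$
Take $\omega$ from Lemma 3.1 and put
$$b=\sum_{\sigma\in H}\sigma(\omega)a_\sigma,\qquad T=\sum_{\sigma\in H}\sigma(\omega S).$$
Then $T$ is $H$-invariant and $\|T-bS\|\le\gamma<|b|\le1$. Thus $T/b$ is a coordinate on $\Delta$, we have $U=\{|T|<|b|\}$, and $|T(\bar x)|\le\gamma$. Choose $\mu\in K$ with $\gamma<|\mu|<|b|$.

Let $e$ be the function equal to $T/b$ on $\Delta$ and to $1$ on the other components. Put $N=\prod_{\sigma\in G}\sigma(e)\in\mathcal O(D_1)$. Then $|N|=|T/b|^{|H|}$ on $U$, and $|N|=1$ outside the translates of $U$. The rational domain
$$D=\{|N|\le|\mu/b|^{|H|}\}\subseteq D_1$$
contains $x$, and $D_L$ is the disjoint union of the translates of $\{|T|\le|\mu|\}\subset U$, indexed by $G/H$. Therefore
$$\mathcal O(D)=\mathcal O(D_L)^G=L\langle T/\mu\rangle^H=L^H\langle T/\mu\rangle .$$

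**Type 3.** Now $\bar x$ lies on the skeleton of an open annulus with coordinate $S$, and $|S(\bar x)|\notin|\mathbb C^\times|$. Choose $h\in\mathcal O(C)$ with $|h(x)|\notin|\mathbb C|$. At $\bar x$, the Laurent series of $h$ has a unique dominant term $aS^d$, and $d\ne0$. So $|h|=|a||S|^d$ on a thinner open annulus.

Hence a closed annulus $r_1\le|S|\le r_2$, with $r_1<|S(\bar x)|<r_2$ and $r_i\in|\mathbb C^\times|$, is a geometric component of a rational domain defined by bounding $|h|$ above and below. Define $D_1,L,G,\Delta$ as before, with $S$ defined over $L$. Let $H$ be the stabilizer of $\Delta$.

Since $h$ is invariant, $|\sigma(S)|=|S|$ everywhere on $\Delta$ for $\sigma\in H$. A unit on a closed annulus has a strictly dominant term. Hence $\|\sigma(S)/S-a_\sigma\|\le\gamma<1$ for suitable constants $a_\sigma$ with $a_1=1$.

Define $b$ and $T$ as above. Then $\|T/(bS)-1\|<1$, so $T$ is an $H$-invariant coordinate on $\Delta$. In particular $T\in\mathcal O(\Delta)^H=\mathcal O(D_1)$. Choose $\mu_1,\mu_2\in K$ with
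$$|b|r_1\le|\mu_1|<|T(\bar x)|<|\mu_2|\le|b|r_2 .$$
The rational domain $\{|\mu_1|\le|T|\le|\mu_2|\}\subseteq D_1$ contains $x$ and has algebra $L^H\langle T/\mu_2,\mu_1/T\rangle$. ∎

## 4. Uniformization of smooth affinoids

### 4.1. Statement

Let $E$ be a complete discretely valued field and let $\pi\in E$ satisfy $0<|\pi|<1$. Let $\Omega$ be a complete real-valued extension of $E$ whose residue field is **algebraic** over that of $E$.

A *pointed* $E$-affinoid $W$ is one equipped with a continuous $E$-homomorphism $\mathcal O(W)\to\Omega$. Fiber products of pointed affinoids are pointed, as are rational domains containing the marked point.

A *model* of $W$ is an $E^\circ$-subalgebra $\mathcal W\subset\mathcal O(W)$, topologically of finite type, with $\mathcal W[1/\pi]=\mathcal O(W)$. It maps to $\Omega^\circ$, so it has a center $\mathfrak p$. We call the model *good* if $\pi$ is a monomial in $\mathcal W_{\mathfrak p}$. Two operations preserve good models.

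* **(M1)** One may adjoin finitely many power-bounded elements. They are integral over $\mathcal W$ and $\mathcal W_{\mathfrak p}$ is normal, so the local ring at the center does not change.
* **(M2)** For $f\notin\mathfrak p$, one may pass to the model $\mathcal W\langle1/f\rangle$ of the rational domain $\{|f|\ge1\}$. The completed local ring at the center does not change.

Fix the following data:

* a directed family $\mathcal E$ of finite extensions of $E$ in $\Omega$, containing $E$, with union $E_\infty$;
* a monic nonconstant polynomial $\theta\in E^\circ[T]$;
* elements $t_i^{(\nu)}\in\Omega^\circ$, for $1\le i\le n$ and $\nu\ge0$, with $\theta(t_i^{(\nu+1)})=t_i^{(\nu)}$.

We assume:

**(P)** For $0\le j<n$, the closure $K_j$ of $E_\infty\big(t_i^{(\nu)}:i\le j,\ \nu\ge0\big)$ in $\Omega$ is perfectoid.

A *level* is a tuple $\lambda=(E',\nu_1,\dots,\nu_n)$ with $E'\in\mathcal E$ and $\nu_i\ge0$. Let $\mathbb B^n_\lambda$ be $\mathbb B^n_{E'}$, pointed by $(t_i^{(\nu_i)})_i$. The iterates $\theta^{\circ\nu_i}$ define a finite pointed map from it to $\mathbb B^n_E$, pointed by $(t_i^{(0)})_i$. For $X$ over $\mathbb B^n_E$, put $X_\lambda=X\times_{\mathbb B^n_E}\mathbb B^n_\lambda$.

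**Theorem 4.1.** *Let $X\to\mathbb B^n_E$ be an étale morphism of pointed affinoids. For some level $\lambda$, the marked point of $X_\lambda$ lies in a rational domain with a good model.*

We use induction on $n$. If $n=0$, then $\mathcal O(X)$ is a product of finite extensions of $E$. The marked point is a rational domain, and its ring of integers is a good model. From now on let $n\ge1$ and $K=K_{n-1}$.

### 4.2. Passing from the limit to a finite level

Use the first $n-1$ sequences to define levels over $\mathbb B^{n-1}_E$. Let $(Y_\alpha)$ be the cofiltered system of all rational domains containing the marked point, at all these levels. The images of the maps $\mathcal O(Y_\alpha)\to\Omega$ lie in $K$, and their union is dense in $K$.

For an affinoid $U$ over $Y_\alpha$, write $U_\beta$ for its base change to $Y_\beta$ and $U_\infty$ for its base change to $K$. If $\mathcal O(U)=\mathcal O(Y_\alpha)\langle G\rangle/(f_1,\dots,f_l)$ for a tuple of variables $G$, then $\mathcal O(U_\infty)=K\langle G\rangle/(f_1,\dots,f_l)$. So functions coming from the $U_\beta$ are dense in $\mathcal O(U_\infty)$.

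**Lemma 4.2.** *Let $g\in\mathcal O(U)$. If $\|g\|<1$ on $U_\infty$, then the same holds on $U_\beta$ for large $\beta$. The same is true for the condition $\|g\|\le1$.*

*Proof.* Suppose first that $U=Y_\alpha\times\mathbb B^s$. All but finitely many coefficients of $g$ have norm less than $1$ on $Y_\alpha$. For each remaining coefficient $a$, impose the rational condition $|a|^N\le|\pi|$ with $N$ large, or the condition $|a|\le1$, respectively.

Now let $U$ be arbitrary. If $\|g\|<1$ on $U_\infty$, some power $g^N$ has residue norm less than $1$. So, for a lift $\tilde g$ of $g$, a series $\tilde g^N-\sum h_if_i$ has Gauss norm less than $1$ in $K\langle G\rangle$. Approximate the $h_i$ by polynomials over some $\mathcal O(Y_\beta)$ and apply the first case.

If $\|g\|\le1$ on $U_\infty$, then $g^N+\sum_{i<N}c_ig^i=0$ there, with $c_i\in K^\circ\langle G\rangle$. Approximate the $c_i$ by polynomials $c_i'$ over some $\mathcal O(Y_\beta)$. By the cases already proved, for large $\beta$ we have $\|c_i'\|\le1$ and $\|g^N+\sum c_i'g^i\|<1$ on $U_\beta$. This forces $\|g\|\le1$ on $U_\beta$. ∎

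Applying the lemma to $1-\sum h_ig_i$ shows that functions $g_i$ generating the unit ideal on $U_\infty$ do so on some $U_\beta$. A rational domain is unchanged by a small perturbation of its defining functions. Hence every rational domain of $U_\infty$ comes from a rational domain of some $U_\beta$.

**Lemma 4.3.** *Let $D$ be a rational domain in $X\times_{\mathbb B^{n-1}_E}Y_\alpha$ such that $D_\infty$ is standard. For large $\beta$ there is a finite étale map $Z\to Y_\beta$ such that $D_\beta$ is isomorphic over $Y_\beta$ to*
$$Z\times\mathbb B^1\qquad\text{or}\qquad\{|c|\le|T|\le1\}\subseteq Z\times\mathbb B^1,$$
*where $c\in\mathcal O(Z)$ is invertible and $\|c\|\le1$.*

*Proof.* We increase $\alpha$ freely, replacing all spaces by their base changes. The space $D$ is smooth of pure dimension $n$ over a field in $\mathcal E$, hence reduced.

*The constants.* Write the field $m\subset\mathcal O(D_\infty)$ as $K(s)$ with $|s|\le1$. By Krasner's lemma we may assume that the minimal polynomial of $s$ comes from a monic polynomial $P$ over $\mathcal O(Y_\alpha)$. By Lemma 4.2 we may assume that $P$ has power-bounded coefficients and invertible discriminant. Let $Z\to Y_\alpha$ be the finite étale cover it defines.

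Approximate $s$ by $s'\in\mathcal O(D)$. By Lemma 4.2 we can arrange that, on $D$, we have $\|s'\|\le1$, the function $P'(s')$ is invertible, and $\|P(s')/P'(s')^2\|$ is as small as we wish. Newton's method gives a root of $P$ in $\mathcal O(D)$ close to $s'$. If the approximation is good enough, its image in the domain $\mathcal O(D_\infty)$ is $s$. This defines a map $D\to Z$.

*The coordinate.* Approximate $T$ by a function on $D$. In the annulus case, also approximate $c$ by a function on $Z$. By Lemma 4.2 we may assume $\|T\|\le1$ on $D$. In the annulus case we may also assume that $T$ and $c$ are invertible, with $\|c\|\le1$ and $\|c/T\|\le1$.

We obtain a morphism $\varphi:D\to\Delta$, where $\Delta$ is one of the two spaces in the statement. The map $\varphi_\infty$ is an isomorphism, because a small perturbation of a coordinate is a coordinate.

*The isomorphism.* Write $\mathcal O(D)=\mathcal O(\Delta)\langle G_1,\dots,G_l\rangle/I$. In the limit, $I$ generates an ideal containing elements $G_i-a_i$, with $a_i\in\mathcal O(\Delta_\infty)$ and $\|a_i\|\le1$. Approximate the $a_i$ and the coefficients expressing $G_i-a_i$ in generators of $I$. By Lemma 4.2 we may then assume that $I$ contains elements
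$$G_i'=G_i-a_i'-H_i,\qquad a_i'\in\mathcal O(\Delta),\quad\|a_i'\|\le1,\quad\|H_i\|<1 .$$
By successive approximation, every element of $\mathcal O(\Delta)\langle G\rangle$ is a convergent series in the $G_i'$ over $\mathcal O(\Delta)$. So $\varphi$ is a closed immersion.

Both spaces are smooth of pure dimension $n$, so $\varphi$ identifies $D$ with a union of connected components of $\Delta$. The idempotent of the complement vanishes on $\Delta_\infty$. By Lemma 4.2 it vanishes for large $\alpha$. ∎

### 4.3. Proof of Theorem 4.1

The base change $X_\infty$ is a pointed curve, étale over $\mathbb B^1_K$. Its marked point is not of type 2, because the residue field of $\Omega$ is algebraic over that of $K$. By Proposition 3.2, the marked point lies in a standard rational domain.

Descend this domain to a finite level and apply Lemma 4.3. We obtain a pointed rational domain $D\subseteq X\times_{\mathbb B^{n-1}_E}Y_\beta$ which is a relative disc or annulus over $Z$.

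The affinoid $Z$ is pointed through $D$. It is étale over $\mathbb B^{n-1}_{E'}$, where $(E',\nu_1,\dots,\nu_{n-1})$ is the level of $Y_\beta$. Apply the induction hypothesis over $E'$, using the members of $\mathcal E$ containing $E'$ and the shifted sequences $t_i^{(\nu_i+\nu)}$. The fields $K_j$ are unchanged, so (P) holds.

We get a pointed rational domain $W_0$ in a further base change of $Z$, with a good model $\mathcal W_0$. Then $D\times_ZW_0$ is a pointed rational domain in $X_\lambda$, for a level $\lambda$ with last entry $0$.

*Disc case.* Take the model $\mathcal W_0\langle T\rangle$. Its completed local ring at the center is that of $\mathcal W_0[T]$, so it is good.

*Annulus case.* By (M1) we may assume $c\in\mathcal W_0$. Since $c$ is invertible on $W_0$, it divides a power of $\pi$ and is a monomial at the center. By (M2) we may assume
$$c=u\,y_1\cdots y_l\quad\text{in }\mathcal W_0 .$$
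Here $u$ is a unit and the $y_j$, possibly repeated, are among the regular parameters dividing $\pi$. We have $l\ge1$, since $|c|<1$ at the marked point.

Choose $j$ such that, with $d=y_1\cdots y_{j-1}$ and $y=y_j$, the marked point satisfies $|dy|\le|T|\le|d|$. These inequalities define a rational domain in $D\times_ZW_0$ with model
$$\mathcal W_0\langle U,U'\rangle/(UU'-y),\qquad U=T/d,\quad U'=dy/T .$$

If $U$ or $U'$ is a unit at the center, the completed local ring is that of a Laurent polynomial ring over $\mathcal W_0$, so the model is good. Otherwise, the elements $UU'-y$, $U$, $U'$ and the parameters other than $y$ dividing $\pi$ form part of a regular system of parameters of $\mathcal W_0\langle U,U'\rangle$ at the center. The quotient is then regular, and $\pi$ is a monomial in it because $y=UU'$. ∎

## 5. Valuations of rank one

Let $M,V,A,z$ be as in Theorem 2, and put $F=\operatorname{Frac}A$. The induction on the rank will require control of denominators.

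A *chain* is a sequence $A=A_0\subseteq\dots\subseteq A_m\subseteq V$ with $A_{i+1}=A_i[\xi_i]$, in which each step is of one of two kinds:

* **(a)** $g_i\xi_i\in A_i$ for a specified nonzero $g_i\in A_i$, called a *denominator* of the chain;
* **(b)** the minimal polynomial of $\xi_i$ over $\operatorname{Frac}A_i$ is a step polynomial with $a\in A_i$, and with $c\in A_i$ in case (AS).

**Proposition 5.1.** *Suppose that $M/F$ is algebraic, $V$ has rank one, and $(A,\mathfrak m,k)$ is local and dominated by $V$. Suppose that the residue field of $V$ is algebraic over $k$. Then there is a chain such that the product of $z$ and all its denominators is a monomial in $(A_m)_V$.*

*Proof.* Let $\Omega$ be the completion of $M$. Since $\mathfrak m$ is finitely generated and $V$ has rank one, the inclusion $A\to\Omega^\circ$ extends to $\widehat A\to\Omega^\circ$. This map may have a kernel. The kernel meets $A$ in zero, so $\widehat A$ is regular at it by (F1).

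Choose lifts $b_j\in A$, for $j\in J$, of a $p$-basis of $k$. The set $J$ may be infinite.

**Step 1: a ground field.** We construct a complete discrete valuation ring $E^\circ\subseteq\widehat A$ with residue field $k$ and a uniformizer $\pi\in A$. It will contain the $b_j$, possibly after finitely many of them are changed. We also construct a presentation
$$\widehat A=E^\circ[[T_1,\dots,T_s]]/I,\qquad T_i\mapsto a_i\in\mathfrak m\setminus\{0\}.$$

In mixed characteristic, take $\pi=p$, the Cohen subring given by (F2), and nonzero generators $a_i$ of $\mathfrak m$.

In characteristic $p$ we adjust the coefficient field, following an idea of Gabber [ILO, Exp. IV]. Choose nonzero generators $a_0,\dots,a_s$ of $\mathfrak m$. By (F2), write $\widehat A=S/I$ with $S=k[[T_0,\dots,T_s]]$, where $T_i\mapsto a_i$ and the coefficient field contains the $b_j$.

Let $Q$ be the kernel of $S\to\Omega$. Since $(S/I)_Q$ is regular, $IS_Q$ is generated by elements $f_1,\dots,f_r\in I$ forming part of a regular system of parameters of $S_Q$. As $Q$ is not maximal, $r\le s$.

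Put $\partial_i=\partial/\partial T_i$, and let $\delta_j$ be $\partial/\partial b_j$ acting on coefficients. Every derivation $\partial$ of $S$ is continuous and satisfies
$$\partial f=\sum_i\partial(T_i)\,\partial_if+\sum_j\partial(b_j)\,\delta_jf ,$$
where the second sum converges for each $f$. The ideal $Q$ is closed. Hence a linear relation among the rows that holds modulo $Q$ for all $\partial_i$ and $\delta_j$ holds for all derivations. By (F3), the columns $(\partial_if_l)_l$ and $(\delta_jf_l)_l$ therefore span $\kappa(Q)^r$.

Suppose that the $\partial_i$-columns alone have rank less than $r$. Choose a $\delta_j$-column outside their span, and a $\partial_i$-column in the span of the remaining $\partial$-columns. Replace $b_j$ by $b_j+T_i$, whose image still lies in $A$, and take the corresponding coefficient field of $S$.

The new partial derivatives are $\partial_i-\delta_j$ and the $\partial_{i'}$ for $i'\ne i$, as one checks on the variables and the new $p$-basis. So the rank increases by one. After finitely many changes, some $r\times r$ minor of $(\partial_if_l)$ lies outside $Q$. Since $r\le s$, we may renumber so that this minor does not involve $\partial_0$. Put $\pi=a_0$ and $E^\circ=k[[T_0]]$.

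**Step 2: an affinoid with coordinates in $A$.** Choose $N$ with $|a_i|^N\le|\pi|$ for all $i$, and put
$$B_1=A[a_1^N/\pi,\dots,a_s^N/\pi]\subseteq V.$$
For the rings $B_i$ below, a hat denotes $\pi$-adic completion.

The ring $B_1$ is $A[U_1,\dots,U_s]/(\pi U_i-a_i^N)$ modulo its $\pi$-power torsion, and $\mathfrak m$ is nilpotent modulo $\pi$ in it. Hence $\widehat B_1$ is topologically of finite type over $E^\circ$. Moreover $\widehat B_1[1/\pi]=\mathcal O(X)$, where $X$ is the zero locus of $I$ in the polydisc $|T_i|^N\le|\pi|$. The map to $\Omega$ marks a point $x\in X$.

We claim that some subfamily $t_1,\dots,t_n$ of $a_1,\dots,a_s$ defines a map $X\to\mathbb B^n_E$ that is étale at $x$.

In characteristic $p$, the functions $f_1,\dots,f_r$ define $X$ near $x$, and the chosen minor does not vanish at $x$. We take the variables outside that minor.

In mixed characteristic, the kernel of $\widehat B_1\to\Omega$ lies over the zero ideal of $B_1$. By (F1), $\mathcal O(X)$ is regular at this kernel. Since $\operatorname{char}E=0$, the space $X$ is smooth at $x$. The $da_i$ generate its module of differentials, so a subfamily is a basis at $x$. This proves the claim.

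Choose $0\ne h\in A$ with $A[1/h]$ regular, and replace $z$ by $zh\,t_1\cdots t_n$. Let $X^0\subseteq X$ be a rational domain containing $x$ on which $(t_i)$ is étale and $z$ is invertible.

**Step 3: the roots.** Put $\theta(T)=T^p-c^{p-1}T$, with $c=0$ in case (R) and $c=\pi^p$ in case (AS). Let $u$ run through the family consisting of $\pi$, the $b_j$ and the $t_i$. Choose $u^{(\nu)}\in V$ with
$$u^{(0)}=u,\qquad\theta(u^{(\nu+1)})=u^{(\nu)}.$$

Make these choices one at a time along a well-ordering, taking a root in the field already generated over $F$ whenever there is one. Each step has degree $1$ or $p$. Hence every finite subextension of the resulting extension of $F$ has $p$-power degree.

Let $\mathcal E$ consist of the fields $E'=E(u^{(\nu_u)})$, where $u$ runs through $\pi$ and the $b_j$, and almost all $\nu_u$ are zero. The polynomial $\theta^{\circ\nu}(T)-\pi$ is Eisenstein, and the residues of the $b_j$ are $p$-independent. Counting ramification index and residue degree gives
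$$E'^{\,\circ}=E^\circ[S_u]/\big(\theta^{\circ\nu_u}(S_u)-u\big). \tag{5.1}$$

We verify (P). In mixed characteristic, (5.1) and the equality $k=k^p[b_j:j\in J]$ show that Frobenius is surjective on $E_\infty^\circ/p$. So $K_0$ is perfectoid. Each $K_j$ is a completed residue field of $K_0\langle T_1^{1/p^\infty},\dots,T_j^{1/p^\infty}\rangle$, hence is perfectoid by (F6).

In characteristic $p$ we have the convergent expansion
$$u^{(\nu)}=\sum_{l\ge0}(-c^{p-1})^l\big(u^{(\nu+l+1)}\big)^p ,$$
and $c$ is a $p$-th power. So the closed subfield $K_j^p$ contains all the elements $u^{(\nu)}$ used to define $K_j$. It then contains $\pi$ and the coefficient field, and hence $E$. Thus $K_j^p=K_j$, and $K_j$ is perfectoid.

Apply Theorem 4.1 to $X^0$. We obtain a level $\lambda$ and a pointed rational domain $W\subseteq X^0_\lambda\subseteq X_\lambda$ with a good model $\mathcal W$.

**Step 4: algebraization.** The level $\lambda$ specifies an exponent $\nu_u$ for every $u$, including the $t_i$. Using the finitely many $u$ with $\nu_u>0$, define the finite free $B_1$-algebra
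$$B_2=B_1[S_u]/\big(\theta^{\circ\nu_u}(S_u)-u\big).$$
It maps to $V$ by $S_u\mapsto u^{(\nu_u)}$. By (5.1), $\widehat B_2[1/\pi]=\mathcal O(X_\lambda)$.

Write $W=\{|e_0|,\dots,|e_l|\le|g|\}$ with $e_i,g\in\widehat B_2$. Since $g$ is invertible on $W$, we may include a power $e_0=\pi^q$ among these functions. Changing $g,e_1,\dots,e_l$ by multiples of $\pi^{q+1}$ does not change $W$. So we may take all of them in $B_2$. Put
$$B_3=B_2[e_0/g,\dots,e_l/g]\subseteq B_2[1/(\pi g)].$$
This is $B_2[U_0,\dots,U_l]/(gU_i-e_i)$ modulo its $\pi$-power torsion. Hence $\widehat B_3$ is a model of $W$.

By (M1) we may assume $\widehat B_3\subseteq\mathcal W$. Since $\mathcal W$ is bounded, $\mathcal W\subseteq\pi^{-q'}\widehat B_3$ for some $q'$. Let $B_4$ be the preimage of $\mathcal W$ in $B_3[1/\pi]$. The isomorphism
$$B_3[1/\pi]/B_3\cong\widehat B_3[1/\pi]/\widehat B_3$$
shows that $B_4$ is finite over $B_3$ and that $\widehat B_4=\mathcal W$. The map $B_4\to\Omega$ has image in $M\cap\Omega^\circ=V$.

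Put $R=(B_4)_V$. The map $R\to\mathcal W_{\mathfrak p}$ is faithfully flat and is an isomorphism modulo every power of $\pi$. So $R$ is regular.

Approximate the regular parameters of $\mathcal W_{\mathfrak p}$ that divide $\pi$ by elements of $R$, modulo $\pi^2$. This changes them only by units. The approximations form part of a regular system of parameters of $R$, and by faithful flatness $\pi$ is a monomial in them.

The elements $z$ and $g$ are invertible on $W$. They therefore divide a power of $\pi$ in $\mathcal W$, and hence in $R$. Thus $\pi gz$ is a monomial in $R$.

The ring $R$ is a domain whose fraction field is algebraic over $F$, and the kernel of $R\to V$ meets $A$ in zero. So this kernel is zero. Hence $R$ is the local ring at the center of the image of $B_4$ in $V$.

**Step 5: the chain.** Pass from $A$ to $B_1$ by steps (a) with denominator $\pi$. Reach the image of $B_2$ by adjoining the elements $u^{(1)},\dots,u^{(\nu_u)}$ one at a time. Then reach the image of $B_4$ by steps (a) whose denominators are powers of $\pi g$.

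By Step 3, each adjunction of a root has degree $p$ or $1$. In degree $p$ it is a step (b). It remains to find monomial denominators for the steps of degree $1$.

In case (R) in characteristic $p$, there are no such steps. Indeed, $B_2\otimes_AF$ is a local artinian ring, and the domain $R\otimes_AF$ is a localization of it. So $B_2\otimes_AF$ is a field.

In the remaining cases let $w=h\pi\prod_{\nu_u>0}u$. It is a monomial in $R$, in the same parameters, because the $b_j$ are units and $ht_1\cdots t_n$ divides $z$. The ring $B_1[1/w]=A[1/w]$ is normal. After inverting $w$, each equation $\theta(X)=u^{(\nu)}$ defines a finite étale algebra, of which the next ring is a direct factor. So all the intermediate rings become normal after inverting $w$. A root that lies in the fraction field of such a ring therefore has a power of $w$ as a denominator. ∎

## 6. Arbitrary rank

### Proof of Theorem 2

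Replace $M$ by the relative algebraic closure of $F=\operatorname{Frac}A$ in $M$. This preserves the hypotheses. By (F1), $V$ now has finite rank, and we use induction on it. In rank zero, take $B=A$.

By (F1), after adjoining finitely many elements of $V$ to $A$, the residue field of $V$ is algebraic over that of $A_V$. We may also replace $A$ by $A_V$. In rank one, Proposition 5.1 now gives the theorem.

Suppose that the rank is at least two. Let $\mathfrak q\subset V$ be the prime such that $\overline V=V/\mathfrak q$ has rank one. Put $V_1=V_{\mathfrak q}$, and let $\overline M=\operatorname{Frac}\overline V$ be its residue field. Both $V_1$ and $\overline V$ are henselian. Every step polynomial over $\overline M$ has a root, as one sees by lifting it to $V_1$. Enlarging $A$ inside $V$ once more, we may assume that $\overline M$ is algebraic over the residue field of $A_{V_1}$.

**Uniformizing $V_1$.** If $\operatorname{char}\overline M=p$, apply the induction hypothesis to $V_1$. Otherwise apply (F4) to $A_{V_1}$. We obtain $f_1,\dots,f_l\in V_1$ such that $z$ is a monomial in
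$$R_1=A[f_1,\dots,f_l]_{V_1}$$
and $\operatorname{Frac}R_1$ is a tower over $F$.

Put $f_0=1$, and choose $f$ among $f_0,\dots,f_l$ so that all $f_i/f$ lie in $V$. Then $f$ is a unit of $R_1$. Let
$$C_0=A[f_0/f,\dots,f_l/f]_V,\qquad P_0=\mathfrak q\cap C_0 .$$
We have $(C_0)_{P_0}=R_1$. Choose a regular system of parameters $y=(y_1,\dots,y_r)$ of $R_1$ lying in $C_0$, and elements $d_0,g,h\in C_0\setminus P_0$, such that
$$hz=g\,y_1^{e_1}\cdots y_r^{e_r},\qquad P_0\,C_0[1/d_0]=y\,C_0[1/d_0]. \tag{6.1}$$

**Uniformizing $\overline V$.** Apply Proposition 5.1 to $A_0=C_0/P_0\subseteq\overline V$ and the element $\bar d_0\bar g\bar h$. We obtain a chain $A_0\subseteq\dots\subseteq A_m$. In $\overline R=(A_m)_{\overline V}$, the elements $\bar d_0,\bar g,\bar h$ and all denominators are monomials in one regular system of parameters $\bar x_1,\dots,\bar x_s$. We may take these parameters in $A_m$.

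**Lifting the chain.** We construct rings $C_{i+1}=C_i[\xi_i]\subseteq V$ with the following properties, where $P_i=\mathfrak q\cap C_i$.

1. $C_i/P_i=A_i$, and $\operatorname{Frac}C_i$ is a tower over $F$.
2. $(C_i)_{P_i}$ is regular with regular system of parameters $y$.
3. $P_i\,C_i[1/d_i]=y\,C_i[1/d_i]$ for some $d_i\in C_i$ whose residue is a monomial in $\bar x_1,\dots,\bar x_s$.

For a step (a), lift the numerator and the denominator to $C_i$. Call the lifted denominator $g_i$, and let $\xi_i$ be the quotient. It lies in $V_1$ and its residue lies in $\overline V$, so it lies in $V$. Since $C_{i+1}[1/g_i]=C_i[1/g_i]$, the three properties hold with $d_{i+1}=d_ig_i$.

For a step (b), lift the minimal polynomial to a step polynomial $\Phi$ over $C_i$. The given root of $\overline\Phi$ lifts to a root $\xi_i\in M$ of $\Phi$. If $\overline\Phi$ is separable, this is Hensel's lemma for $V_1$. Otherwise $\overline\Phi$ has only one root, and any root of $\Phi$ in $M$ will do. The element $\xi_i$ is integral over $V$, so it lies in $V$.

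The ring $(C_i)_{P_i}$ is normal and $\overline\Phi$ is irreducible over its residue field. Hence $\Phi$ is irreducible over $\operatorname{Frac}C_i$. It follows that $C_{i+1}=C_i[X]/(\Phi)$ is finite free over $C_i$ and that $P_{i+1}=P_iC_{i+1}$. The three properties hold with $d_{i+1}=d_i$.

**The last modification.** Lift the $\bar x_j$ to $x_j\in C_m$. Let $d$ be a power of $d_m$ with $dP_m\subseteq yC_m$. Choose $\rho=(x_1\cdots x_s)^N$ with $N$ so large that $\bar d$, $\bar g$ and $\bar h$ divide $\bar\rho$ in $\overline R$. Put
$$y_i'=\frac{y_i}{d\rho}\in\mathfrak q,\qquad C=C_m[y_1',\dots,y_r'],\qquad R=C_V .$$

Then $P_m\subseteq\rho\,y'C$. Hence $y'C=\mathfrak q\cap C$ and $R/y'R=\overline R$. The localization of $R$ at the prime $y'R$ is $(C_m)_{P_m}$, which has dimension $r$. So $\dim R\ge r+s$. The maximal ideal of $R$ is generated by the $r+s$ elements $x_j,y_i'$. Thus $R$ is regular with these parameters.

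Let $w$ be one of $d,g,h$. There are a unit $u\in R$ and a product $x^{\mathbf a}$ of powers of the $x_j$, dividing $\rho$, such that
$$w-u\,x^{\mathbf a}\in P_mR\subseteq\rho\,y'R .$$
So $w$ is a unit times $x^{\mathbf a}$. By (6.1) and the equalities $y_i=d\rho y_i'$, the element $hz$ is a monomial in $R$. Hence so is $z$.

Finally, $R$ is the localization at the center of a finitely generated $A$-subalgebra of $V$, and its fraction field is a tower over $F$. ∎

### Proof of Theorem 1

By Zorn's lemma, choose an algebraic extension $M$ of $F^h$ that is maximal among those whose finite subextensions all have $p$-power degree. Then $M$ is henselian and has no extension of degree $p$. So every step polynomial over $M$ has a root in $M$.

Apply Theorem 2 to $A[Z]$ and the product of the elements of $Z$. This gives assertions 1 and 2. Assertion 3 follows from $F'^h=F'F^h\subseteq M$. ∎

### Proof of Corollary 3

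We may assume that $X=\operatorname{Spec}A$ and that $Z$ is defined by nonzero elements $z_1,\dots,z_l$. Let $V\supseteq A$ be a valuation ring of an algebraic closure of $k(X)$. Choose $z$ among the $z_i$ so that all $z_i/z$ lie in $V$.

Apply Theorem 2 to $A[z_1/z,\dots,z_l/z]$ and $z$. If $V$ has residue characteristic zero, apply (F4) to the localization at the center instead. By quasi-excellence, the locus where the resulting scheme is regular and $\{z=0\}$ has strict normal crossings support is open. After inverting one element outside the center, we obtain a finitely generated $A$-algebra $B\subseteq V$ such that $\operatorname{Spec}B$ is regular and has the last two required properties.

The valuation rings containing $B$ form an open subset of the space of all such $V$. This Zariski–Riemann space is quasi-compact, so finitely many $B$ suffice. ∎

### Proof of Corollary 4

In the henselian case, apply Theorem 2 to each finitely generated $A$-subalgebra of $V$. If $V$ is perfect, apply it in the henselization, which is also perfect. The resulting towers are purely inseparable, so they lie in $\operatorname{Frac}V$. ∎
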